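\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Bx}{\mathfrak{B}}
\newcommand{\Tb}{\mathfrak{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newtheorem*{unremark}{Remark}
\numberwithin{equation}{section}

\title[Wigner waves on arithmetic surfaces]{Wigner Waves and a Rate of Quantum Unique Ergodicity on Arithmetic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

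\begin{document}

\begin{abstract}
We study Hecke--Maass forms on compact arithmetic hyperbolic surfaces at the scale of the wavelength. We prove that their $L^p$ norms are bounded for some $p>2$, and that their mass equidistributes in almost every ball whose radius is large compared with the wavelength. Each of their Benjamini--Schramm limits has energy one, and almost surely has the autocorrelation predicted by Berry. We also give a new proof of Lindenstrauss's quantum unique ergodicity theorem for these surfaces, with a logarithmic rate. The results are unconditional and hold for every form. We do not prove that the limits are Gaussian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Berry's conjecture and Wigner waves}

Berry \cite{Berry} made two predictions about a high frequency eigenfunction of a chaotic surface. Its autocorrelation over a region containing many wavelengths should be the Bessel function $J_0$, and its values should be Gaussian.

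Abert, Bergeron and Le Masson \cite{ABLM} gave these predictions a precise meaning. Take an eigenfunction of mean square $1$, look at it from a random point and frame, and rescale so that its eigenvalue becomes $1$. As the eigenvalue grows, the resulting random functions have subsequential limits in law. These limits are isometry invariant random solutions $F$ of the Helmholtz equation on $\R^2$, called \emph{Wigner waves}. The \emph{energy} of $F$ is $\mathbb{E}|F(0)|^2\le 1$. Conjecture 1 of \cite{ABLM} says that in negative curvature $F$ is always the Gaussian wave with covariance $J_0$.

Much weaker statements are open. Problem 3 of \cite{ABLM} asks whether energy can be lost, and Problem 1 asks for a proof that $F$ is not a single sine wave in a random direction. Quantum unique ergodicity (QUE) does not settle either question, since it only concerns sets of fixed size. It does not even imply that $F\neq0$.

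We work in the arithmetic setting. Let $\mathcal{O}$ be an Eichler order in an indefinite division quaternion algebra over $\Q$. Let $\Gamma\subset G=\mathrm{PSL}_2(\R)$ be the image of its units of norm $1$. Then $M=\Gamma\backslash\HH$ is a compact hyperbolic surface, possibly with cone points, and $X=\Gamma\backslash G$ is its unit tangent bundle. Both are given volume $1$. A \emph{Hecke--Maass form} is a function $\phi$ on $M$ with
\[
\Delta\phi=(\tfrac14+\lambda^2)\phi,\qquad \|\phi\|_2=1,
\]
that is an eigenfunction of the Hecke operators away from the discriminant of $\mathcal{O}$. We always assume $\lambda\ge10$. Our first theorem is the first of Berry's two predictions.

\begin{theorem}\label{T:wigner}
Let $F$ be a Wigner wave of any sequence of Hecke--Maass forms on $M$. Then $F$ has energy $1$, and for every $\zeta\in\R^2$, almost surely,
\[
\lim_{\Lambda\to\infty}\frac1{\pi\Lambda^2}\int_{|z|\le\Lambda}F(z+\zeta)\overline{F(z)}\,dz=J_0(|\zeta|).
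\]
\end{theorem}

This is a statement about individual realizations: each one carries the same energy and spreads it evenly over all directions. In particular it solves Problems 1 and 3 of \cite{ABLM} for Hecke--Maass forms on $M$.

\subsection*{Conservation of energy}

The assertion about the energy comes from a moment bound.

\begin{theorem}\label{T:Lp}
There is an absolute constant $p>2$ such that $\|\phi\|_p\le C(M)$ for every Hecke--Maass form $\phi$ on $M$. Consequently $\|\phi\|_1\ge c(M)>0$.
\end{theorem}

The earlier unconditional bounds known to us for general Hecke--Maass forms all grow with $\lambda$. On compact arithmetic surfaces, Iwaniec and Sarnak \cite{IS} and Marshall \cite{Marshall} saved a power of $\lambda$ over the local estimates. On the modular surface, a preprint of Ki \cite{Ki} gives $\|\phi\|_4\ll_\varepsilon\lambda^\varepsilon$. The fourth moment has been evaluated on that surface under the generalized Lindel\"of hypothesis \cite{BK}, and unconditionally for the sparse family of dihedral forms on non-compact congruence surfaces \cite{HK}.

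\subsection*{Equidistribution: a rate, and the smallest scale}

Rudnick and Sarnak \cite{RS} conjectured that the microlocal lifts $\omega_\phi$ converge to the volume on $X$. We recall the definition in Section \ref{S:notation}; for a function $b$ on $M$ one has $\omega_\phi(b)=\int b|\phi|^2$. For general surfaces see \cite{AN,DJ} and the recent survey \cite{Non}. For Hecke--Maass forms the conjecture is a theorem of Lindenstrauss \cite{Lin06}. His proof combines the entropy bound of \cite{BL} with measure rigidity, and gives no rate. A rate would follow from subconvexity through Watson's formula \cite{Watson}. Holowinsky and Soundararajan \cite{HS} obtained a logarithmic rate for holomorphic forms on the modular surface, using the cusp and Deligne's bound. Neither is available here.

\begin{theorem}\label{T:QUE}
For every Hecke--Maass form $\phi$ on $M$ and every $b\in C^4(X)$,
\[
\Big|\omega_\phi(b)-\int_Xb\Big|\le C(M)\,\|b\|_{C^4}\Big(\frac{\log\log\lambda}{\log\lambda}\Big)^{1/4}.
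\]
\end{theorem}

Equidistribution persists, in most balls, all the way down to the wavelength.

\begin{theorem}\label{T:planck}
There is an absolute constant $\kappa>0$ such that, for every Hecke--Maass form $\phi$ on $M$ and every $\rho\in[\lambda^{-1},1]$,
\[
\int_M\Big|\frac1{\vol\,B(z,\rho)}\int_{B(z,\rho)}|\phi|^2-1\Big|\,dz\le C(M)\big((\lambda\rho)^{-\kappa}+(\log\lambda)^{-\kappa}\big).
\]
\end{theorem}

The balls are taken in $\HH$. Equidistribution in almost every ball of radius $\lambda^{-1+\varepsilon}$ was proved by Humphries \cite{Hum} on the modular surface under the generalized Lindel\"of hypothesis, and in \cite{HK} for dihedral forms.

\subsection*{The method}

A Hecke eigenfunction $\Phi$ on $X$ satisfies $|\Phi|\lesssim P|\Phi|$, where $P$ is an average of Hecke operators with positive coefficients. The inequality survives when $|\Phi|$ is replaced by its quadratic mean over geodesic tubes. By a zero density theorem, $P$ is small on all but a few automorphic representations. So the averaged modulus is bounded by a small error plus a few Casimir eigenfunctions.

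These eigenfunctions, unlike the microlocal lift of $\phi$, do not oscillate along the geodesic flow. They therefore solve a Klein--Gordon equation in the two transverse directions. Conservation of energy for this equation keeps them from concentrating on atypical geodesics, and this gives Theorem \ref{T:QUE}. The Strichartz estimate keeps them from concentrating on $\theta^{-6/5}$ tubes of width $\theta$. Since $6/5>1$, a bilinear estimate then controls $|\phi|^2$ at every scale.

Several ingredients are borrowed. The amplifier is that of \cite{IS}. Hecke operators were used to bound the mass of tubes in \cite{RS,BL}, and Marshall \cite{Marshall} estimated returns to a single tube spectrally. Humphries and Thorner \cite{HT} applied zero density to the $L$-functions attached to $\phi$ itself, which gives results for most $\phi$. Here it is applied to the spectrum of $|\Phi|$, so that no form has to be discarded. The link between tubes and $L^4$ norms is due to Bourgain, Sogge and Blair \cite{Bou,Sog,BS}. The threshold of $\theta^{-1}$ tubes is the one in the projection theorem of Ledrappier and Lindenstrauss \cite{LL}.

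\medskip

Section \ref{S:notation} fixes notation and states the zero density theorem. Section \ref{S:main} contains the main estimate. Theorem \ref{T:QUE} is proved in Section \ref{S:QUE}, and Theorems \ref{T:Lp}, \ref{T:planck} and \ref{T:wigner} in Section \ref{S:planck}. Section \ref{S:problems} lists what remains open.

\section{Hecke eigenfunctions and the principal series}\label{S:notation}

\subsection{Notation}

Implied constants may depend on $\mathcal{O}$ and on fixed cutoff functions. A norm without a subscript is an $L^2$ norm or an operator norm on $L^2$. Put
\[
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
v(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad
a(t)=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix}.
\]
The geodesic flow is $p\mapsto pa(t)$. We have $u(x)a(t)=a(t)u(e^tx)$ and $v(y)a(t)=a(t)v(e^{-t}y)$. Let $U,V,H$ be the generators of these three subgroups, seen as vector fields on $X$. Then $[H,U]=-U$, $[H,V]=V$ and $[U,V]=-2H$. The Casimir operator is
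\begin{equation}\label{e:casimir}
\Omega=H^2+H+UV=H^2-H+VU.
\end{equation}
Since $X$ is compact, $L^2(X)$ is the sum of the eigenspaces of $\Omega$. Let $\Pi_c$ be the projection on the eigenspace with eigenvalue $c\in\R$.

We write $R(g)\Phi(p)=\Phi(pg)$ and $R(\beta)=\int_G\beta(g)R(g)\,dg$. Then
\begin{equation}\label{e:Ad}
\begin{gathered}
UR(a(t))=e^tR(a(t))U,\qquad VR(a(t))=e^{-t}R(a(t))V,\\
VR(u(x))=R(u(x))(V+2xH-x^2U).
\end{gathered}
\end{equation}
For $n\ge0$, $0<\theta\le1$ and $C\ge2$, define boxes and tubes by
\begin{align*}
\Bx_n(C)&=\{g\in G:\ |g_{11}|,|g_{21}|,|g_{22}|\le C,\ |g_{12}|\le Ce^{-n}\},\\
\Tb_\theta(C)&=\{g\in G:\ |g_{11}|,|g_{22}|\le C,\ |g_{12}|,|g_{21}|\le C\theta\}.
\end{align*}
We omit $C$ when $C=2$. The box $\Bx_n(C)$ is stable under inversion and has volume $\asymp_Ce^{-n}$. Moreover $\Bx_n(C)\Bx_n(C')\subset\Bx_n(2CC')$. If $\theta=e^{-n/2}$, then $\Tb_\theta(C)=a(-n/2)\Bx_n(C)a(n/2)$.

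\subsection{Hecke operators}

For $m$ prime to the discriminant of $\mathcal{O}$, let $\mathcal{O}(m)$ be the set of elements of reduced norm $m$, and set
\[
T_m\Phi(p)=m^{-1/2}\sum_{\gamma\in\mathcal{O}(1)\backslash\mathcal{O}(m)}\Phi(\gamma p).
\]
These operators are self-adjoint, preserve positivity, and commute with each other and with $R(G)$. A \emph{Hecke eigenfunction} is any joint eigenfunction of the $T_m$ in $L^2(X)$. If $\ell$ is prime then $T_\ell^2=T_{\ell^2}+1$. Hence the absolute values of the eigenvalues of $T_\ell$ and $T_{\ell^2}$ add up to at least $1$, and every Hecke eigenfunction satisfies
\begin{equation}\label{e:subharm}
|\Phi|\le(T_\ell+T_{\ell^2})|\Phi|.
\end{equation}

The orthogonal complement of the constants in $L^2(X)$ is a sum of joint eigenspaces of $\Omega$ and the $T_m$. By \cite{JL}, each corresponds to a cuspidal representation $\sigma$ of $\GL_2$ over $\Q$ with trivial central character and bounded level. At a prime where the quaternion algebra ramifies, $\sigma$ is a twist of the Steinberg representation. So $\sigma$ is not dihedral, and $\Sym^2\sigma$ is cuspidal on $\GL_3$ by \cite{GJ}. The eigenvalues of $T_\ell$ and $T_{\ell^2}$ are the $\ell$-th coefficients of $L(s,\sigma)$ and $L(s,\Sym^2\sigma)$. Each of $\sigma$ and $\Sym^2\sigma$ determines the Casimir eigenvalue $c$, and has analytic conductor $\lesssim(1+|c|)^2$.

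We use the following unconditional log-free zero density estimate.

\begin{theorem}[Thorner--Zaman \cite{TZ}]\label{T:TZ}
There is an absolute constant $C_0$ with the following property. Let $Q\ge1$ and $0<\eta\le\frac12$. Consider the cuspidal representations $\Sigma$ of $\GL_2$ or $\GL_3$ over $\Q$ with trivial central character and analytic conductor at most $Q$. The total number of zeros of the functions $L(s,\Sigma)$ in the region $\mathrm{Re}\,s>1-\eta$, $|\mathrm{Im}\,s|\le Q$ is $O(Q^{C_0\eta})$.
\end{theorem}

\subsection{The representation generated by $\phi$}

Put $s=\frac12+i\lambda$. The principal series acts on $L^2(\R)$ by
\[
\pi_\lambda(g)w(x)=|(g^{-1})'(x)|^s\,w(g^{-1}x).
\]
In this model $U=-\partial_x$, $H=s+x\partial_x$ and $V=2sx+x^2\partial_x$. Let $\vartheta=2\arctan x$. The vectors $e_k=\pi^{-1/2}(1+x^2)^{-s}e^{ik\vartheta}$, $k\in\Z$, form an orthonormal basis. With $E^\pm=H\pm\frac i2(U+V)$, one computes
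\begin{equation}\label{e:raising}
(U-V)e_k=-2ik\,e_k,\qquad E^\pm e_k=(s\pm k)e_{k\pm1}.
\end{equation}
There is a $G$-equivariant isometry $\iota:L^2(\R)\to L^2(X)$ with $\iota(e_0)=\phi$. Every function in its image is a Hecke eigenfunction. Put $\phi_k=\iota(e_k)$. The microlocal lift of Zelditch \cite{Zel} is
\[
\omega_\phi(b)=\sum_{k\in\Z}\langle b\phi,\phi_k\rangle .
\]

\section{Main estimate}\label{S:main}

This section concerns arbitrary Hecke eigenfunctions. The bounds are uniform, and $\lambda$ does not appear.

\begin{theorem}\label{T:main}
Let $\Phi\in L^2(X)$ be a Hecke eigenfunction of norm $1$.
\begin{enumerate}
\item There is $\kappa_0=\kappa_0(M)>0$ with the following property. Let $b$ be real, with $\int_Xb=0$ and $\|b\|_{C^1}\le1$. Let $n\ge1$, $0<\varepsilon\le1$, and
\[
S=\Big\{p\in X:\ \Big|\int_0^nb(pa(t))\,dt\Big|\ge\varepsilon n\Big\}.
\]
Then $\int_S|\Phi|^2\lesssim n^2\exp(-\kappa_0\varepsilon^4n)$.
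\item There is an absolute constant $\kappa_1>0$ with the following property. If $0<\theta\le1$ and $S\subset X$ is a Borel set with $\vol(S\Tb_\theta)\le C\theta^{4/5}$, then $\int_S|\Phi|^2\lesssim_C\theta^{\kappa_1}$.
\end{enumerate}
\end{theorem}

Fix an even function $\beta\ge0$ in $C_c^\infty((-2,2)^4)$ with $\beta(1,0,0,1)>0$. Let $\beta_n$ be the probability density on $G$ proportional to $\beta(g_{11},e^ng_{12},g_{21},g_{22})$. It is supported in $\Bx_n$. Derivatives of $R(\beta_n)\Psi$ are obtained by differentiating $\beta_n$ under left translation. This costs a factor $O(e^n)$ for $U$, and a factor $O(1)$ for $V$ and $H$. Thus for every $j\ge0$,
\begin{equation}\label{e:smooth}
\|H^jR(\beta_n)\|+\|H^jVR(\beta_n)\|\lesssim_j1,\qquad
\|H^jUR(\beta_n)\|+\|\Omega R(\beta_n)\|\lesssim_je^n.
\end{equation}

\subsection{Spectral side}

The next proposition replaces $\Phi$ by smoothed Casimir eigenfunctions. It contains all the arithmetic in the paper.

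\begin{prop}\label{P:spectral}
There is an absolute constant $C_1$ such that, for all $n\ge1$, $0<\eta\le\frac14$ and all Borel sets $S\subset X$,
\[
\int_S|\Phi|^2\lesssim n^2e^{-2\eta^2n}+e^{C_1\eta n}\sup_{\Psi_0}\int_{S\Bx_n}|R(\beta_n)\Psi_0|^2 .
\]
The supremum is over unit vectors $\Psi_0\in L^2(X)$ such that $\Omega\Psi_0=c\Psi_0$ for some $c$ with $|c|\le e^{(1+2\eta)n}$.
\end{prop}

Put $L=e^{\eta n}$. We may assume that $L$ is larger than a constant depending on $\mathcal{O}$, since otherwise the first term on the right is $\gtrsim1$. Fix a non-zero $\chi\ge0$ in $C_c^\infty((1,2))$ and set
\[
P=\frac1L\sum_{\ell\text{ prime}}\chi(\ell/L)\log\ell\ (T_\ell+T_{\ell^2}).
\]
Trivially $\|P\|\lesssim L$.

\begin{lem}\label{L:exceptional}
There is a set $\mathcal{E}\subset[-e^{(1+2\eta)n},e^{(1+2\eta)n}]$ with $\#\mathcal{E}\lesssim e^{4C_0\eta n}$ such that $\|P\Pi_c\|\lesssim ne^{-\eta^2n}$ for every other $c$ in this interval.
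\end{lem}

\begin{proof}
The representations $\sigma$ and $\Sym^2\sigma$ that occur have analytic conductor at most some $Q\asymp e^{4n}$. Let $\mathcal{E}$ consist of $0$, together with the Casimir eigenvalues of those $\sigma$ for which $L(s,\sigma)L(s,\Sym^2\sigma)$ has a zero in the region of Theorem \ref{T:TZ}. That theorem bounds $\#\mathcal{E}$.

Let $\Sigma$ be $\sigma$ or $\Sym^2\sigma$ for one of the remaining $\sigma$, and write $-\frac{L'}{L}(s,\Sigma)=\sum_m\Lambda_\Sigma(m)m^{-s}$. The explicit formula \cite[Chapter 5]{IK} gives
\[
\sum_m\Lambda_\Sigma(m)\chi(m/L)=-\sum_z\widetilde\chi(z)L^z+O(L^{1/2}\log Q).
\]
Here $z$ runs over the non-trivial zeros, and the Mellin transform $\widetilde\chi$ decays rapidly in the critical strip. There are $O(\log(Q(2+|t|)))$ zeros with $|\mathrm{Im}\,z-t|\le1$. So the zeros of height at most $Q$ contribute $O(L^{1-\eta}n)$, and the others contribute $O(1)$.

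By the Kim--Sarnak bound \cite{KS}, the unramified Satake parameters of $\Sigma$ at $\ell$ have modulus at most $\ell^{7/32}$. Proper prime powers therefore contribute $O(L^{3/4})$ to the left-hand side; the boundedly many ramified primes contribute $O(L^{1/2})$. Hence the eigenvalue of $P$ on $\sigma$ is $O(nL^{-\eta})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:spectral}]
Define
\[
F(p)=\Big(\frac1{\vol\,\Bx_n}\int_{\Bx_n}|\Phi(pg)|^2dg\Big)^{1/2},
\]
and define $F'$ in the same way using $\Bx_n(8)$. Both functions have norm $1$. By Fubini's theorem, $\int_S|\Phi|^2\le\int_{S\Bx_n}F^2$.

Summing \eqref{e:subharm} over $\ell$ gives $|\Phi|\lesssim P|\Phi|$. The operator $P$ is a positive combination of left translations, so Minkowski's inequality gives $F\lesssim PF$. For $g\in\Bx_n$ we have $\Bx_n\subset g\Bx_n(8)$, so $F(p)\lesssim F'(pg)$. Averaging against $\beta_n$ yields $F\lesssim R(\beta_n)F'$. Since $P$ preserves positivity, we get the pointwise bound
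\[
F\lesssim R(\beta_n)PF'=\sum_cR(\beta_n)\Pi_cPF'.
\]

We split the sum into three parts. By \eqref{e:smooth}, the terms with $|c|>e^{(1+2\eta)n}$ add up to a function of norm $\lesssim Le^{-2\eta n}=e^{-\eta n}$. By Lemma \ref{L:exceptional}, the other terms with $c\notin\mathcal{E}$ add up to a function of norm $\lesssim ne^{-\eta^2n}$. There remain $O(e^{4C_0\eta n})$ terms, each of which is $O(L)$ times a function $R(\beta_n)\Psi_0$ as in the statement. Take the norm in $L^2(S\Bx_n)$.
\end{proof}

\subsection{Geometric side}

For $c\in\R$ put $\mu=(1+|c|)^{1/2}$.

\begin{definition}
A smooth function $\Psi$ on $X$ with $\Omega\Psi=c\Psi$ is \emph{balanced} if
\[
\|H^j\Psi\|\le1,\qquad\|H^jU\Psi\|\le\mu,\qquad\|H^jV\Psi\|\le\mu\qquad(0\le j\le3).
\]
\end{definition}

\begin{lem}\label{L:decomp}
Let $\Omega\Psi_0=c\Psi_0$ and $\|\Psi_0\|=1$. Then
\[
R(\beta_n)\Psi_0=\sum_{k\ge0}N_k\,R(a(-t_k))\Psi^{(k)},
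\]
where each $\Psi^{(k)}$ is balanced with eigenvalue $c$, $t_k\in\R$, $N_k\ge0$, and $\sum_kN_k\lesssim n$.
\end{lem}

\begin{proof}
Put $\Psi=R(\beta_n)\Psi_0$. For $\chi\in C_c^\infty(\R)$, the operator $\chi(-iU)$ is the integral of $R(u(x))$ against a Schwartz function of $x$. It has norm at most $\|\chi\|_\infty$, preserves smoothness, and commutes with $\Omega$. Its commutator with $H$ is the operator associated with $-\xi\chi'(\xi)$.

Choose a smooth partition of unity $1=\chi_0(\xi)+\sum_{k\ge1}\chi_1(e^{-k}\xi)$, with $\chi_0$ and $\chi_1$ compactly supported and $0\notin\mathrm{supp}\,\chi_1$.

Apply $H^j$, $H^jU$ or $H^jV$ to $\chi_0(-iU)\Psi$. Using \eqref{e:Ad}, and integrating by parts in $x$ to remove $U$, we obtain a finite sum of fixed bounded operators applied to $H^i\Psi$ and $H^iV\Psi$ with $i\le j+1$. By \eqref{e:smooth}, $\chi_0(-iU)\Psi$ is thus a bounded multiple of a balanced function.

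Now let $k\ge1$ and $N=\min(1,e^{n-k})$. For $\chi\in C_c^\infty(\R\setminus\{0\})$, put $\chi^\flat(\xi)=\chi(\xi)/(i\xi)$, so that
\[
\chi(-ie^{-k}U)=e^{-k}U\chi^\flat(-ie^{-k}U).
\]
The bounds \eqref{e:smooth} on $H^j\Psi$ and $H^jU\Psi$ show that $\|H^j\chi(-ie^{-k}U)\Psi\|\lesssim_{j,\chi}N$. So $\Psi_k=\chi_1(-ie^{-k}U)\Psi$ satisfies $\|H^j\Psi_k\|\lesssim N$ and $\|H^jU\Psi_k\|\lesssim e^kN$. By \eqref{e:casimir},
\[
V\Psi_k=e^{-k}(c-H^2+H)\,\chi_1^\flat(-ie^{-k}U)\Psi ,
\]
whence $\|H^jV\Psi_k\|\lesssim\mu^2e^{-k}N$. Define $t_k$ by $e^{t_k}=\mu e^{-k}$. By \eqref{e:Ad}, $R(a(t_k))\Psi_k$ is $O(N)$ times a balanced function.
\end{proof}

\begin{lem}\label{L:balanced}
Let $\Psi$ be balanced. Then, uniformly in $p\in X$,
\begin{equation}\label{e:trace}
\int_{-1/4}^{1/4}|\Psi(pu(x))|^2dx+\int_{-1/4}^{1/4}|\Psi(pv(y))|^2dy\lesssim1 .
\end{equation}
Moreover $\|\Psi\|_{L^6(X)}\lesssim\mu^{1/4}$.
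\end{lem}

\begin{proof}
For $|x|,|y|\le\frac12$ let
\[
g(x,y)=(1-xy)^{-1/2}\begin{pmatrix}1&x\\y&1\end{pmatrix}.
\]
Then $g(x,0)=u(x)$, $g(0,y)=v(y)$, and
\[
g^{-1}\partial_xg=\frac{U-yH}{1-xy},\qquad g^{-1}\partial_yg=\frac{V+xH}{1-xy}.
\]
The map $(x,y,t)\mapsto g(x,y)a(t)$ is a diffeomorphism onto its image. The Sobolev inequality in $t\in[0,1]$ and the compactness of $X$ give, for every smooth $\Psi'$,
\begin{equation}\label{e:slice}
\iint|\Psi'(pg(x,y))|^2dx\,dy\lesssim\|\Psi'\|^2+\|H\Psi'\|^2.
\end{equation}

Let $f(x,y)$ be $\Psi(pg(x,y))$ times a cutoff that is supported in $(-\frac12,\frac12)^2$ and equals $1$ on $[-\frac14,\frac14]^2$. Put $q=(1-xy)^{-2}$. The derivative $\partial_x\partial_y$ of $\Psi(pg(x,y))$ equals $q\,UV\Psi$ plus a combination, with bounded coefficients, of $UH\Psi$, $HV\Psi$, $H^2\Psi$, $U\Psi$, $V\Psi$ and $H\Psi$. Since $UV\Psi=(c-H^2-H)\Psi$, the bound \eqref{e:slice} gives
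\begin{equation}\label{e:KG}
\partial_x\partial_yf-cqf=f_1,\qquad\|f\|\lesssim1,\qquad\|\nabla f\|+\|f_1\|\lesssim\mu .
\end{equation}
We claim that
\begin{equation}\label{e:2D}
\sup_x\int|f|^2dy+\sup_y\int|f|^2dx\lesssim1,\qquad\|f\|_6\lesssim\mu^{1/4}.
\end{equation}
The first bound contains \eqref{e:trace}. Integrating the sixth power of the second over $p$ gives the bound on $\|\Psi\|_6$. If $|c|\le1$, both bounds follow from Sobolev's inequalities. So assume $|c|>1$, and hence $|c|\asymp\mu^2$.

Multiplying \eqref{e:KG} by $\partial_x\bar f$ gives the conservation law
\[
\partial_y|\partial_xf|^2-c\,\partial_x(q|f|^2)=2\,\mathrm{Re}(f_1\partial_x\bar f)-c(\partial_xq)|f|^2 .
\]
The right-hand side has $L^1$ norm $O(\mu^2)$. Integrate over the half-planes $\{x\le x_0\}$ and $\{y\le y_0\}$, and then exchange the roles of $x$ and $y$. We get
\begin{equation}\label{e:flux}
\sup_x\int\big(|f|^2+\mu^{-2}|\partial_yf|^2\big)dy+\sup_y\int\big(|f|^2+\mu^{-2}|\partial_xf|^2\big)dx\lesssim1 .
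\end{equation}
This proves the first half of \eqref{e:2D}.

For the second half we use Strichartz's estimate \cite{Str}: a solution of the Klein--Gordon equation on $\R^{1+1}$ is bounded in $L^6(\R^2)$ by the $H^{1/2}\times H^{-1/2}$ norm of its Cauchy data. Take $x+y$ or $x-y$ as time, according to the sign. By Duhamel's formula and Cauchy--Schwarz,
\[
\|h\|_6\lesssim N^{1/2}\|(\partial_x\partial_y\pm1)h\|
\]
for every smooth $h$ supported in a square of side $N$. After rescaling, if $h$ is supported in a square of side $O(\mu^{-1/2})$ and $c'$ is a real constant with $|c'|\asymp\mu^2$, then
\[
\|h\|_6\lesssim\mu^{-13/12}\|(\partial_x\partial_y-c')h\|.
\]
Take a smooth partition of unity $(\chi_Q)$ adapted to boundedly overlapping squares $Q$ of side $\asymp\mu^{-1/2}$. Put
\[
e_Q=\int_Q\big(|f|^2+\mu^{-2}|\nabla f|^2+\mu^{-3}|f_1|^2\big).
\]
By \eqref{e:KG} and \eqref{e:flux}, $\sum_Qe_Q\lesssim1$ and $e_Q\lesssim\mu^{-1/2}$. On $Q$ the function $cq$ differs from a constant $c'$ by $O(\mu^{3/2})$. So $\|(\partial_x\partial_y-c')(\chi_Qf)\|\lesssim\mu^{3/2}e_Q^{1/2}$, and $\|\chi_Qf\|_6\lesssim\mu^{5/12}e_Q^{1/2}$. Therefore
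\[
\|f\|_6^6\lesssim\mu^{5/2}\sum_Qe_Q^3\lesssim\mu^{3/2}.\qedhere
\]
\end{proof}

We also need the classical large deviation bound for the volume. For an interval $J$, write $b_J(p)=\int_Jb(pa(t))\,dt$.

\begin{lem}\label{L:LD}
There is $\kappa_2=\kappa_2(M)>0$ such that, for $b$ as in Theorem \ref{T:main}, $n\ge1$, $|J|\le n$ and $D\ge0$,
\[
\vol\{|b_J|\ge D\}\lesssim\exp(-\kappa_2D^2/n).
\]
\end{lem}

\begin{proof}
By invariance we may take $J=[0,t_0]$. Expanding horocycles equidistribute exponentially fast \cite{Burger}: there is $\kappa>0$ such that $\int_0^1b(pu(x)a(t))\,dx=O(e^{-\kappa t})$ for $t\ge0$, uniformly in $p$. (One passes from Sobolev norms to the $C^1$ norm by smoothing.)

Fix $p$, and consider the function $x\mapsto b_J(pu(x))$ on $[0,1]$. Let $k\log2\le t_0$. On a dyadic interval of length $2^{-k}$, the contribution of the times $t\le k\log2$ varies by $O(1)$, and the contribution of the later times has mean $O(1)$. So the dyadic martingale of this function starts at $O(1)$, has bounded increments, and is within $O(1)$ of the function after $O(n)$ steps. Apply Azuma's inequality, and average over $p$.
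\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{T:main}}

Proposition \ref{P:spectral} and Lemma \ref{L:decomp} give
\begin{equation}\label{e:master}
\int_S|\Phi|^2\lesssim n^2\Big(e^{-2\eta^2n}+e^{C_1\eta n}\sup_{t\in\R}\sup_\Psi\int_{S\Bx_na(t)}|\Psi|^2\Big),
\end{equation}
where $\Psi$ runs over the balanced functions with $|c|\le e^{(1+2\eta)n}$.

\medskip

(1) We may assume that $\varepsilon n$ is larger than a fixed constant. Each element of $\Bx_n$ can then be written $v(y)a(\tau)u(x)$ with $|y|,|\tau|\lesssim1$ and $|x|\lesssim e^{-n}$. Right multiplication by any of the three factors changes $b_{[0,n]}$ by $O(1)$. Hence $|b_{[-t,n-t]}|\ge\frac23\varepsilon n$ on $S\Bx_na(t)$.

Let $J_+$ and $J_-$ be the intersections of $[-t,n-t]$ with $[0,\infty)$ and $(-\infty,0]$. Then $S\Bx_na(t)\subset S_+\cup S_-$, where $S_\pm=\{|b_{J_\pm}|\ge\frac13\varepsilon n\}$. For $|y|\le\frac14$, right multiplication by $v(y)$ changes $b_{J_+}$ by $O(1)$. By \eqref{e:trace} and Lemma \ref{L:LD},
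\begin{align*}
\int_{S_+}|\Psi|^2&=2\int_X\int_{-1/4}^{1/4}(\mathbf{1}_{S_+}|\Psi|^2)(pv(y))\,dy\,dp\\
&\lesssim\vol\{|b_{J_+}|\ge\tfrac14\varepsilon n\}\lesssim e^{-\kappa_2\varepsilon^2n/16}.
\end{align*}
The set $S_-$ is treated in the same way, using $u(x)$. Now take $\eta$ in \eqref{e:master} to be a small constant times $\varepsilon^2$.

\medskip

(2) We may assume $\theta=e^{-n/2}$ with $n\ge1$. Apply \eqref{e:master} to the Hecke eigenfunction $R(a(n/2))\Phi$ and the set $S'=Sa(-n/2)$. We have $\vol(S'\Bx_n)=\vol(S\Tb_\theta)\le Ce^{-2n/5}$. By H\"older's inequality and Lemma \ref{L:balanced},
\[
\int_{S'\Bx_na(t)}|\Psi|^2\lesssim_Ce^{-4n/15}\mu^{1/2}\lesssim e^{-n/60+\eta n/2}.
\]
Take for $\eta$ a small absolute constant. \qed

\section{Quantum unique ergodicity with a rate}\label{S:QUE}

Let $K=\mathrm{PSO}_2$. We say that a function $b$ on $X$ has weight $d$ if it transforms under $K$ in the same way as $\phi_d$. The next lemma is a quantitative form of the construction of the microlocal lift in \cite{Zel,Wol,Lin01}.

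\begin{lem}\label{L:lift}
If $b\in C^1(X)$ has weight $d$, then for all smooth vectors $w,w'$,
\[
\langle b\,\iota(w),\iota(w')\rangle=\omega_\phi(b)\,\langle e^{id\vartheta}w,w'\rangle+O\Big(\frac{1+|d|}{\lambda}\|b\|_{C^1}\|(U-V)w\|\,\|w'\|\Big).
\]
\end{lem}

\begin{proof}
Put $b_{j,k}=\langle b\phi_j,\phi_k\rangle$. This vanishes unless $k=j+d$, and $b_{0,d}=\omega_\phi(b)$. The adjoint of $E^+$ is $-E^-$. Integrating by parts in $\langle bE^+\phi_j,\phi_{k+1}\rangle$ and using \eqref{e:raising}, we find
\[
(s+j)\,b_{j+1,k+1}=(s+k)\,b_{j,k}+O(\|b\|_{C^1}).
\]
Since $|s+j|\ge\lambda$ and $|b_{j,k}|\le\|b\|_\infty$, it follows that
\[
b_{j,j+d}=b_{0,d}+O\big(|j|(1+|d|)\lambda^{-1}\|b\|_{C^1}\big).
\]
Expand $w$ and $w'$ in the basis $(e_j)$ and apply Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:QUE}]
Suppose first that $b$ has weight $d$, mean $0$, and $\|b\|_{C^1}\le1$. Fix a unit vector $w\in C_c^\infty((-1,1))$ and put $w_t(x)=e^{t/2}w(e^tx)$. Then $|\iota(w_t)(p)|=|\iota(w)(pa(t))|$.

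Let $n=\frac12\log\lambda$. For $n/2\le t\le3n/2$ we have
\[
\|(U-V)w_t\|\lesssim e^t+\lambda e^{-t}\lesssim\lambda^{3/4},\qquad
\langle e^{id\vartheta}w_t,w_t\rangle=1+O(|d|\lambda^{-1/4}).
\]
Put $\Phi=\iota(w_{3n/2})$. Lemma \ref{L:lift} and a change of variable give
\[
\omega_\phi(b)=\int_Xb\big(pa(\tfrac{3n}2-t)\big)\,|\Phi(p)|^2dp+O\big((1+|d|)\lambda^{-1/4}\big).
\]
Average over $t$, and apply Theorem \ref{T:main}(1) to the real and imaginary parts of $b$. For every $\varepsilon>0$ we get
\[
|\omega_\phi(b)|\lesssim\varepsilon+n^2\exp(-\kappa_0\varepsilon^4n)+(1+|d|)\lambda^{-1/4}.
\]
Choose $\varepsilon$ to be a large constant times $(\log\log\lambda/\log\lambda)^{1/4}$. The right-hand side is then $O((1+|d|)\varepsilon)$.

For general $b$, subtract the mean and decompose into weights. The component of weight $d$ has $C^1$ norm $O((1+|d|)^{-3}\|b\|_{C^4})$, so the bounds can be summed.
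\end{proof}

For a smooth function $\alpha$ on the circle $\R\cup\{\infty\}$, put $\Phi_\alpha=\iota(\alpha e_0)$. By \eqref{e:raising}, $\|(U-V)(\alpha e_0)\|\lesssim_\alpha1$. So Lemma \ref{L:lift} and the proof just given also show that
\begin{equation}\label{e:QUEalpha}
\Big|\int_Xb\,\Phi_\alpha\overline{\Phi_{\alpha'}}-\langle\alpha e_0,\alpha'e_0\rangle\int_Xb\Big|\lesssim_{\alpha,\alpha'}\|b\|_{C^4}(\log\lambda)^{-1/5}.
\end{equation}

\begin{unremark}
Let $\phi$ be any normalized Laplace eigenfunction on $M$, lying in an eigenspace of dimension $m$. Then $\iota(w)$ is an orthogonal sum of at most $m$ Hecke eigenfunctions, and Theorem \ref{T:main} holds for it with an extra factor $m$. So Theorem \ref{T:QUE} holds with $\log\log\lambda$ replaced by $\log m+\log\log\lambda$. In particular, the Rudnick--Sarnak conjecture for all eigenfunctions on $M$ would follow from the multiplicity bound $m=\lambda^{o(1)}$.
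\end{unremark}

\section{Down to the wavelength}\label{S:planck}

We now convert Theorem \ref{T:main}(2) into bounds for $|\phi|^2$ at each frequency. We may assume that $\lambda$ is large.

Fix a small coordinate neighborhood $\cU$ of the identity in $G$, such that $g[-3,3]\subset(-4,4)$ for all $g\in\overline{\cU}$. We work on $p\,\cU$ for some $p\in X$. All estimates are uniform in $p$. Since $X$ is compact, it suffices to prove them on any fixed smaller neighborhood of the identity.

\subsection{Boundary data}

Let $\Theta(g,x)=\log(\mathrm{Im}\,z/|z-x|^2)$, where $z=g\cdot i$. If $\alpha\in C_c^\infty((-3,3))$ and $g\in\cU$, then
\begin{equation}\label{e:poisson}
\pi_\lambda(g)(\alpha e_0)(x)=A_\alpha(g,x)\,e^{i\lambda\Theta(g,x)}.
\end{equation}
Here $A_\alpha=\pi^{-1/2}\alpha(g^{-1}x)e^{\Theta/2}$ is smooth, independent of $\lambda$, and supported in $|x|<4$.

Fix a unit vector $w\in C_c^\infty((-1,1))$. For $Y=(x,\xi)\in\R^2$ and $f\in L^2(\R)$, put
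\[
\psi_Y(x')=\lambda^{1/4}w(\lambda^{1/2}(x'-x))\,e^{i\lambda\xi(x'-x)},\qquad
\cW f(Y)=\Big(\frac\lambda{2\pi}\Big)^{1/2}\langle f,\psi_Y\rangle .
\]
The wave packet transform $\cW:L^2(\R)\to L^2(\R^2)$ is an isometry. Let $m_\theta(f)$ be the supremum of $\int_Q|\cW f|^2$ over all squares $Q$ of side $\theta$.

\begin{lem}\label{L:data}
There is $f\in L^2(\R)$, with $\|f\|\lesssim1$, that has the following properties.
\begin{enumerate}
\item For $\alpha\in C_c^\infty((-3,3))$ and $g\in\cU$,
\[
\Phi_\alpha(pg)=\lambda^{1/2}\int A_\alpha(g,x)e^{i\lambda\Theta(g,x)}\overline{f(x)}\,dx+O_\alpha(\lambda^{-2}).
\]
\item For each $\theta\in[\lambda^{-1/2},1]$ we can write $f=f'+f''$, with $m_\theta(f')\lesssim\theta^{6/5}$ and $\|f''\|^2\lesssim\theta^{\kappa_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal{D}\subset\R^2$ be a large fixed square centered at $0$. Put
\[
\mathsf{c}(Y)=(2\pi)^{-1/2}\,\mathbf{1}_{\mathcal{D}}(Y)\,\overline{\iota(\psi_Y)(p)},\qquad f=\cW^*\mathsf{c}.
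\]
Let $h$ be the function \eqref{e:poisson}. Since $\cW^*\cW=1$,
\[
\Phi_\alpha(pg)=\iota(h)(p)=\frac\lambda{2\pi}\int\langle h,\psi_Y\rangle\,\iota(\psi_Y)(p)\,dY .
\]
The integral over $\mathcal{D}$ contributes $\lambda^{1/2}\langle h,f\rangle$. Outside $\mathcal{D}$, the product $\langle h,\psi_Y\rangle$ vanishes unless $|x|\le5$. In that case it is $O((\lambda^{1/2}|\xi|)^{-N})$ for every $N$, by integration by parts. Sobolev's inequality on $X$ gives $|\iota(\psi_Y)(p)|\lesssim(\lambda|\xi|)^2$ there. This proves (1).

We next bound $|\mathsf{c}|^2$ by the mass of tubes. For $(0,\xi)\in\mathcal{D}$ and $t\in[0,1]$, put
\[
\psi'_{\xi,t}=e^{i\lambda t}\,\pi_\lambda\big(a(-t)v(-\xi/2)\big)\psi_{(0,\xi)}.
\]
With $y=\xi/2$, we have
\[
\psi'_{\xi,0}(x)=\frac{\lambda^{1/4}}{1+yx}\,w\Big(\frac{\lambda^{1/2}x}{1+yx}\Big)\exp\Big(2i\lambda\Big[\frac{yx}{1+yx}-\log(1+yx)\Big]\Big).
\]
The bracket vanishes to second order at $x=0$. So, as a function of $\lambda^{1/2}x$ and $\xi$, the function $\lambda^{-1/4}\psi'_{\xi,0}$ has bounded support and bounded derivatives. Also $\psi'_{\xi,t}(x)=e^{-t/2}\psi'_{\xi,0}(e^{-t}x)$. Hence $\|\partial_\xi^i\partial_t^j\psi'_{\xi,t}\|\lesssim1$ for $i,j\le1$. Define a function on $X$ by
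\[
\varrho=\sum_{i,j\in\{0,1\}}\iint\big|\iota(\partial_\xi^i\partial_t^j\psi'_{\xi,t})\big|^2d\xi\,dt .
\]
It is an integral of squared moduli of Hecke eigenfunctions of bounded norm. So $\int_X\varrho\lesssim1$, and Theorem \ref{T:main}(2) holds with $\varrho$ in place of $|\Phi|^2$.

By Sobolev's inequality in $(\xi,t)$, we have $|\iota(\psi'_{\xi,t})|^2\lesssim\varrho$ everywhere on $X$. Therefore
\[
|\mathsf{c}(x,\xi)|^2\lesssim\varrho\big(p\,u(x)v(\xi/2)a(t)\big)\qquad(0\le t\le1).
\]
For $E\subset\mathcal{D}$, let $S_E\subset X$ be the set of these points with $(x,\xi)\in E$ and $t\in[0,1]$. Integrating, we get $\int_E|\mathsf{c}|^2\lesssim\int_{S_E}\varrho$. In particular $\|f\|\le\|\mathsf{c}\|\lesssim1$.

Tile the plane by squares of side $\theta$. Let $E$ be the part of $\mathcal{D}$ covered by the tiles on which $|\mathsf{c}|^2$ has mass greater than $\theta^{6/5}$. There are $O(\theta^{-6/5})$ such tiles. The contribution of each to $S_E\Tb_\theta$ lies in one set $p'\Tb_\theta(C)$ with $C\lesssim1$, whose volume is $O(\theta^2)$. So $\vol(S_E\Tb_\theta)\lesssim\theta^{4/5}$, and Theorem \ref{T:main}(2) gives $\int_E|\mathsf{c}|^2\lesssim\theta^{\kappa_1}$.

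Put $f''=\cW^*(\mathbf{1}_E\mathsf{c})$ and $f'=\cW^*(\mathbf{1}_{E^c}\mathsf{c})$. The kernel of $\cW\cW^*$ is $O(k(Y-Y'))$, where $k(Y)=\lambda(1+\lambda^{1/2}|Y|)^{-10}$ has bounded integral. By Cauchy--Schwarz, $|\cW f'|^2\lesssim k*|\mathbf{1}_{E^c}\mathsf{c}|^2$. Hence $m_\theta(f')\lesssim\theta^{6/5}$.
\end{proof}

\subsection{A bilinear estimate}

Write $\delta=x_1-x_2$, $m=(x_1+x_2)/2$ and
\[
D(g;m,\delta)=\Theta(g,x_1)-\Theta(g,x_2).
\]
For a smooth amplitude $A(g,x_1,x_2)$, supported in a fixed compact subset of $\cU\times(-4,4)^2$, put
\[
\cB_A(f_1,f_2)(g)=\lambda\iint A\,e^{i\lambda D}\,\overline{f_1(x_1)}f_2(x_2)\,dx_1dx_2 .
\]
Fix $\chi_0\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and put
\[
A_{\le r}=\chi_0(\delta/r)A,\qquad A_r=A_{\le r}-A_{\le r/2}.
\]
The second part of the next lemma refines an argument of H\"ormander \cite{Hor}.

\begin{lem}\label{L:bilinear}
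There is an absolute constant $r_0\in(0,1)$ such that the following hold.
\begin{enumerate}
\item $\|\cB_A(f_1,f_2)\|_1\lesssim\|A\|_{C^6}\|f_1\|\|f_2\|$. The same bound holds for $\cB_{A_r}$, uniformly in $r>0$.
\item Let $\lambda^{-1}\le r\le r_0$ and $\theta=\max(r,(\lambda r)^{-1})$. Then
\[
\|\cB_{A_r}(f,f)\|_2\lesssim_A\big(\theta^{-1}m_\theta(f)\big)^{1/2}\|f\|+\theta\|f\|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The hyperbolic gradient of $\Theta$ at $z=g\cdot i$ is the unit vector pointing toward $x$. In an orthonormal frame we write it as $e^{i\varphi(z,x)}$. For $|x|\le4$ we have $|\partial_x\varphi|\asymp1$, and $\varphi(z,\cdot)$ stays in an interval whose length is bounded away from $2\pi$. In particular $|\nabla_gD|\asymp|\delta|$. All derivatives of $D$ in $(g,m)$ are $O(|\delta|)$.

\smallskip

(1) Let $\chi(g,x)$ be a fixed cutoff, and let $\mathcal{P}h(g)=\lambda^{1/2}\int\chi e^{i\lambda\Theta}h\,dx$. Integration by parts shows that the kernel of $\mathcal{P}^*\mathcal{P}$ is $O(\lambda(1+\lambda|\delta|)^{-2})$, so $\|\mathcal{P}\|\lesssim1$. Expand $A$ as a Fourier integral in its five variables and apply Cauchy--Schwarz. This bounds $\|\cB_A(f_1,f_2)\|_1$ by a constant times $\|\widehat A\|_1\|f_1\|\|f_2\|$. Finally $\|\widehat{A_r}\|_1\lesssim\|\widehat A\|_1\lesssim\|A\|_{C^6}$.

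\smallskip

(2) We first show that, for every $h\in L^2(\R^2)$,
\begin{equation}\label{e:hormander}
\Big\|\lambda\iint A_r\,e^{i\lambda D}h(m,\delta)\,dm\,d\delta\Big\|_2^2\lesssim r^{-1}\|h\|^2 .
\end{equation}
By symmetry we may restrict to $\delta\in[r/2,2r]$. Put $\varphi_j=\varphi(z,x_j)$. The gradient of $D$ in $z$ has length $\mathsf{r}=2\sin(|\varphi_1-\varphi_2|/2)\asymp r$. Up to a constant, its argument is $\mathsf{a}=(\varphi_1+\varphi_2)/2$. For small $r$,
\[
|\partial_\delta\mathsf{r}|\asymp1,\quad|\partial_m\mathsf{r}|\lesssim r,\qquad
|\partial_m\mathsf{a}|\asymp1,\quad|\partial_\delta\mathsf{a}|\lesssim r .
\]
So if $r_0$ is small enough, the gradient of $D(\cdot;m,\delta)-D(\cdot;m',\delta')$ has length at least a constant times $|\delta-\delta'|+r|m-m'|$. All its derivatives are at most a constant times the same quantity. Let $\mathcal{S}$ be the operator in \eqref{e:hormander}. By integration by parts, the kernel of $\mathcal{S}^*\mathcal{S}$ is
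\[
O\big(\lambda^2(1+\lambda|\delta-\delta'|+\lambda r|m-m'|)^{-10}\big).
\]
Schur's test gives \eqref{e:hormander}.

Now introduce the ambiguity function and its normalized square,
\[
\mathcal{A}_f(\delta,\xi)=\int f(m+\tfrac\delta2)\overline{f(m-\tfrac\delta2)}\,e^{-i\lambda\xi m}dm,\qquad
\nu_f=\frac\lambda{2\pi}|\mathcal{A}_f|^2 .
\]
Let $h(m,\delta)=\overline{f(x_1)}f(x_2)\mathbf{1}_{|\delta|\le2r}$. Split $h$ according to whether its frequency in $m$ is at most $C\lambda r$ or not, where $C$ is a large constant.

At a frequency $\tau$ with $|\tau|\ge C\lambda r$, the Fourier transform in $m$ of $A_re^{i\lambda D}$ is $O(|\tau|^{-3})$, by integration by parts. That of $h$ is at most $\|f\|^2$. So the high frequencies contribute $O((\lambda r)^{-1}\|f\|^2)$ pointwise to $\cB_{A_r}(f,f)$. We apply \eqref{e:hormander} to the low frequencies. By Plancherel's theorem, it remains to prove that
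\begin{equation}\label{e:ambiguity}
\int_{|Y|\le2Cr}\nu_f(Y)\,dY\lesssim\frac r\theta\,m_\theta(f)\|f\|^2 .
\end{equation}

Let $[\cdot,\cdot]$ be the standard symplectic form on $\R^2$, and put $\psi=\psi_{(0,0)}$. We use two standard consequences of Moyal's orthogonality relations \cite{Gro}:
\begin{align}
\Big|\int|\cW f(Y')|^2e^{i\lambda[Y,Y']}dY'\Big|&=|\mathcal{A}_f(Y)|\,|\mathcal{A}_\psi(Y)|,\label{e:moyal1}\\
\int\nu_f(Y')e^{i\lambda[Y,Y']}dY'&=|\mathcal{A}_f(Y)|^2.\label{e:moyal2}
\end{align}
Comparing Fourier transforms, we see that the autocorrelation of $|\cW f|^2$ is $\nu_f*\nu_\psi$. The probability density $\nu_\psi$ has half of its mass in a ball of radius $O(\lambda^{-1/2})$ about $0$. Since $\theta\ge\lambda^{-1/2}$, for each fixed $C'$ we get
\begin{equation}\label{e:large}
\int_{|Y|\le C'\theta}\nu_f\lesssim\iint_{|Y-Y'|\lesssim\theta}|\cW f(Y)|^2|\cW f(Y')|^2\lesssim m_\theta(f)\|f\|^2 .
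\end{equation}
If $\theta=r$, this is \eqref{e:ambiguity}. Otherwise $\theta=(\lambda r)^{-1}$. Choose a Schwartz function $k\ge0$ that is at least $1$ on $\{|Y|\le2C\}$ and has compactly supported Fourier transform. By \eqref{e:moyal2},
\[
\int\nu_f(Y)k(Y/r)\,dY\lesssim\lambda r^2\int_{|Y'|\lesssim\theta}\nu_f(Y')\,dY' .
\]
Since $\lambda r^2=r/\theta$, \eqref{e:ambiguity} again follows from \eqref{e:large}.
\end{proof}

From now on, $f$ is the function given by Lemma \ref{L:data}. For $\alpha,\alpha'\in C_c^\infty((-3,3))$, let $A$ be $A_\alpha(g,x_1)\overline{A_{\alpha'}(g,x_2)}$ times a cutoff in $g$ that equals $1$ near the identity. Write $\cB_A=\cB_A(f,f)$. Near the identity,
\begin{equation}\label{e:product}
(\Phi_\alpha\overline{\Phi_{\alpha'}})(pg)=\cB_A(g)+O(\lambda^{-1}).
\end{equation}
The next proposition has no loss in $\lambda$, which allows us to sum over all scales.

\begin{prop}\label{P:scales}
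There is an absolute constant $\kappa_3>0$ such that, for $\lambda^{-1}\le r\le r_0$ and $\theta=\max(r,(\lambda r)^{-1})$,
\[
\|\cB_{A_r}\|_1\lesssim\theta^{\kappa_3},\qquad\|\cB_{A_r}\|_2\lesssim\theta^{-1/2}.
\]
\end{prop}

\begin{proof}
The second bound follows from Lemma \ref{L:bilinear}(2), since $m_\theta(f)\le\|f\|^2\lesssim1$. For the first, write $f=f'+f''$ as in Lemma \ref{L:data}. By Lemma \ref{L:bilinear}(2), $\cB_{A_r}(f',f')$ is $O(\theta^{1/10})$ in $L^2$, and hence in $L^1$. By Lemma \ref{L:bilinear}(1), the terms involving $f''$ are $O(\theta^{\kappa_1/2})$ in $L^1$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Lp}}

By a partition of unity on the circle, $\phi$ is a sum of boundedly many functions $\Phi_\alpha$, each $\alpha$ having small support. Right translation by $K$ rotates $\alpha$. So we may assume that $\alpha$ is supported very near $0$. Take $\alpha'=\alpha$, and take the cutoff in $g$ so small that $A$ is supported in $|\delta|\le r_0/2$. Then
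\[
\cB_A=\cB_{A_{\le1/\lambda}}+\sum_r\cB_{A_r},
\]
where $r$ runs over the numbers $2^j/\lambda\le r_0$ with $j\ge1$.

The first term is bounded, by Cauchy--Schwarz. For $1<q<2$, interpolation in Proposition \ref{P:scales} gives
\[
\|\cB_{A_r}\|_q\lesssim\theta^{\kappa_3(2/q-1)-(1-1/q)}.
\]
Fix $q$ so close to $1$ that the exponent is positive. The sum over $r$ then consists of two geometric series, and is $O(1)$. By \eqref{e:product}, $\|\Phi_\alpha\|_{2q}\lesssim1$. This proves the theorem with exponent $2q$. The lower bound on $\|\phi\|_1$ follows from H\"older's inequality. \qed

\subsection{Local averages}

For $z\in\R^2$ put $Z_z=z_1H+z_2(U+V)/2$. The map $z\mapsto\exp(Z_z)\cdot i$ is the Riemannian exponential map at $i$. Fix a smooth radial probability density $\chi$, supported in the unit disc. For a function $B$ on $X$ or on $G$, put
\[
\cM_\rho B(g)=\int_{\R^2}\chi(z)\,B(g\exp(\rho Z_z))\,dz .
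\]

\begin{prop}\label{P:local}
There is an absolute constant $\kappa_4>0$ such that, for all smooth functions $\alpha,\alpha'$ on the circle and all $\rho\in[\lambda^{-1},\lambda^{-1/2}]$,
\[
\big\|\cM_\rho(\Phi_\alpha\overline{\Phi_{\alpha'}})-\langle\alpha e_0,\alpha'e_0\rangle\big\|_{L^1(X)}\lesssim_{\alpha,\alpha'}(\lambda\rho)^{-\kappa_4}+(\log\lambda)^{-\kappa_4}.
\]
\end{prop}

\begin{proof}
The operator $\cM_\rho$ commutes with $R(K)$, and any two short arcs can be rotated simultaneously into $(-3,3)$. By a partition of unity we may therefore assume \eqref{e:product}. Put $\Lambda=\lambda\rho$ and $\Lambda_0=(\log\lambda)^{1/200}$. We may assume that both are large. Choose $r_-\asymp\Lambda_0/\lambda$ and $r_+\asymp\Lambda^{-1/2}$ of the form $2^j/\lambda$, and write
\[
\cB_A=B_{\rm low}+B_{\rm mid}+B_{\rm high},
\]
the three amplitudes being $A_{\le r_-}$, $A_{\le r_+}-A_{\le r_-}$ and $A-A_{\le r_+}$.

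By Proposition \ref{P:scales}, $\|B_{\rm mid}\|_1\lesssim\Lambda_0^{-\kappa_3}+\Lambda^{-\kappa_3/2}$.

Next, $\cM_\rho B_{\rm high}=\cB_{A'}$, where
\[
A'=(1-\chi_0(\delta/r_+))\int\chi(z)\,A(g\exp(\rho Z_z),x_1,x_2)\,e^{i\lambda(D(g\exp(\rho Z_z))-D(g))}dz .
\]
The phase is $\Lambda\delta$ times a function of $(g,x_1,x_2,z)$ that has bounded derivatives, and whose gradient in $z$ is bounded below. On the support, $\Lambda|\delta|\gtrsim\Lambda^{1/2}$. Each derivative of $A'$ costs a factor $O(\Lambda)$, while each integration by parts in $z$ gains $\Lambda^{-1/2}$. So $\|A'\|_{C^6}\lesssim\Lambda^{-1}$. By Lemma \ref{L:bilinear}(1), $\|\cM_\rho B_{\rm high}\|_1\lesssim\Lambda^{-1}$.

Finally, differentiating under the integral gives $|\nabla B_{\rm low}|\lesssim(\lambda r_-)^2\|f\|^2\lesssim\Lambda_0^2$. The same bound holds for $\cM_\rho B_{\rm low}$.

Put $B=\cM_\rho(\Phi_\alpha\overline{\Phi_{\alpha'}})$. We have shown that, on a fixed neighborhood of $p$, the function $B$ is within
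\[
O(\Lambda_0^{-\kappa_3}+\Lambda^{-\kappa_3/2}+\Lambda^{-1})
\]
in $L^1$ of a function with Lipschitz constant $O(\Lambda_0^2)$. Let $\widetilde B$ be the average of $B$ against a smooth bump on $G$ of radius $\Lambda_0^{-3}$. On a smaller neighborhood, $\|B-\widetilde B\|_1$ satisfies the same bound, up to an extra $O(\Lambda_0^{-1})$.

Each value of $\widetilde B$ is the integral of $\Phi_\alpha\overline{\Phi_{\alpha'}}$ against a function of mean $1$ and $C^4$ norm $O(\Lambda_0^{21})$. By \eqref{e:QUEalpha},
\[
\widetilde B=\langle\alpha e_0,\alpha'e_0\rangle+O(\Lambda_0^{21}\Lambda_0^{-40}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:planck}]
Apply Proposition \ref{P:local} with $\alpha=\alpha'=1$ and radius $\rho'=(\rho/\lambda)^{1/2}$. Convolving the normalized indicator function of a ball of radius $\rho$ with the kernel of $\cM_{\rho'}$ changes it by $O(\rho'/\rho)$ in $L^1(\HH)$. So the averages of $|\phi|^2$ and of $\cM_{\rho'}|\phi|^2$ over balls of radius $\rho$ differ by $O(\rho'/\rho)$ in $L^1(M)$. Since $\lambda\rho'=\rho/\rho'=(\lambda\rho)^{1/2}$, the theorem follows.
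\end{proof}

\subsection{Proof of Theorem \ref{T:wigner}}

The Wigner wave $F$ is a limit in law, in $C^\infty(\R^2)$, of the random functions
\[
F_\phi(z)=\phi(p\exp(Z_z/\lambda)),
\]
where $p$ is uniform in $X$. (Rescaling by $\lambda$ or by $(\frac14+\lambda^2)^{1/2}$ gives the same limit.) By Theorem \ref{T:Lp}, the variables $|F_\phi(0)|^2$ are uniformly integrable. Hence $\mathbb{E}|F(0)|^2=1$.

Fix $\zeta\in\R^2$ and put $\alpha=\exp(i(\zeta_1\cos\vartheta+\zeta_2\sin\vartheta))$. Then $\langle\alpha e_0,e_0\rangle=J_0(|\zeta|)$. The derivative of $\Theta(\exp(Z_z),x)$ at $z=0$ is $(\cos\vartheta,\sin\vartheta)$, and its second derivatives are bounded uniformly in $x$. So
\[
\pi_\lambda(\exp(Z_\zeta/\lambda))e_0=\alpha e_0+O_\zeta(\lambda^{-1})\quad\text{in }L^2(\R).
\]
For bounded $z$, the elements $\exp(Z_{z+\zeta}/\lambda)$ and $\exp(Z_z/\lambda)\exp(Z_\zeta/\lambda)$ are at distance $O(\lambda^{-2})$. Since $\|\nabla\phi\|\lesssim\lambda$, we get
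\[
F_\phi(z+\zeta)=\Phi_\alpha(p\exp(Z_z/\lambda))+O(\lambda^{-1})\quad\text{in }L^2(X).
\]
Fix $\Lambda\ge1$, and apply Proposition \ref{P:local} with $\alpha'=1$ and $\rho=\Lambda/\lambda$. Letting $\lambda\to\infty$ and using Fatou's lemma, we obtain
\begin{equation}\label{e:final}
\mathbb{E}\Big|\int\chi(z)F(\Lambda z+\zeta)\overline{F(\Lambda z)}\,dz-J_0(|\zeta|)\Big|\lesssim_\zeta\Lambda^{-\kappa_4}.
\end{equation}

The field $F$ is stationary and square integrable. By Wiener's ergodic theorem, the averages of $F(z+\zeta)\overline{F(z)}$ over large discs converge almost surely. The smooth radial averages in \eqref{e:final} converge to the same limit. By \eqref{e:final}, this limit is $J_0(|\zeta|)$. \qed

\section{Some problems}\label{S:problems}

Theorem \ref{T:wigner} shows that almost every ergodic component of $F$ has the covariance of the Gaussian wave. For real Hecke--Maass forms, this reduces Conjecture 1 of \cite{ABLM} to Berry's second prediction, which our argument does not address.

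\begin{problem}
Is every Wigner wave of a sequence of real Hecke--Maass forms Gaussian?
\end{problem}

The exponent in Theorem \ref{T:Lp} is very close to $2$, because it depends on the constant $C_0$ of the zero density theorem.

\begin{problem}
Does Theorem \ref{T:Lp} hold for $p=4$?
\end{problem}

Compactness is more than a convenience in Lemma \ref{L:exceptional}. The symmetric square $L$-function of an Eisenstein series has a pole at $1$, so on a surface with cusps the whole continuous spectrum is exceptional for the operator $P$.

\begin{problem}
Extend Theorems \ref{T:wigner}--\ref{T:planck} to Hecke--Maass cusp forms on the modular surface.
\end{problem}

\begin{thebibliography}{99}

\bibitem{ABLM} M. Abert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv preprint, October 2018.

\bibitem{AN} N. Anantharaman and S. Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007).

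\bibitem{Berry} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).

\bibitem{BS} M. Blair and C. Sogge, \emph{Refined and microlocal Kakeya--Nikodym bounds for eigenfunctions in two dimensions}, Anal. PDE 8 (2015).

\bibitem{Bou} J. Bourgain, \emph{Geodesic restrictions and $L^p$-estimates for eigenfunctions of Riemannian surfaces}, in Linear and Complex Analysis, Amer. Math. Soc., 2009.

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

\bibitem{Burger} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990).

\bibitem{BK} J. Buttcane and R. Khan, \emph{On the fourth moment of Hecke--Maass forms and the random wave conjecture}, Compos. Math. 153 (2017).

\bibitem{DJ} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018).

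\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{Gro} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.

\bibitem{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. 172 (2010).

\bibitem{Hor} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).

\bibitem{Hum} P. Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. 371 (2018).

\bibitem{HK} P. Humphries and R. Khan, \emph{On the random wave conjecture for dihedral Maa{\ss} forms}, Geom. Funct. Anal. 30 (2020).

\bibitem{HT} P. Humphries and J. Thorner, \emph{New variants of arithmetic quantum ergodicity}, arXiv preprint, 2024.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

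\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem{JL} H. Jacquet and R. Langlands, \emph{Automorphic Forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv preprint, 2023.

\bibitem{KS} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H. Kim, J. Amer. Math. Soc. 16 (2003).

\bibitem{LL} F. Ledrappier and E. Lindenstrauss, \emph{On the projections of measures invariant under the geodesic flow}, Int. Math. Res. Not. (2003).

\bibitem{Lin01} E. Lindenstrauss, \emph{On quantum unique ergodicity for $\Gamma\backslash\HH\times\HH$}, Int. Math. Res. Not. (2001).

\bibitem{Lin06} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

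\bibitem{Marshall} S. Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. 165 (2016).

\bibitem{Non} S. Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.

\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem{Sog} C. Sogge, \emph{Kakeya--Nikodym averages and $L^p$-norms of eigenfunctions}, Tohoku Math. J. 63 (2011).

\bibitem{Str} R. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. 44 (1977).

\bibitem{TZ} J. Thorner and A. Zaman, \emph{An unconditional $\GL_n$ large sieve}, Adv. Math. 378 (2021).

\bibitem{Watson} T. Watson, \emph{Rankin triple products and quantum chaos}, Ph.D. thesis, Princeton University, 2002.

\bibitem{Wol} S. Wolpert, \emph{The modulus of continuity for $\Gamma_0(m)\backslash\HH$ semi-classical limits}, Comm. Math. Phys. 216 (2001).

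\bibitem{Zel} S. Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. 55 (1987).

\end{thebibliography}

\end{document}
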